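\documentclass[letterpaper]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Not every Riemann surface is an embedded minimal surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every open Riemann surface can be conformally embedded in $\R^3$, and can be conformally immersed there as a minimal surface. We prove that the two cannot always be done at once, even if the embedding is allowed to be incomplete and non-proper: almost every once-punctured surface of genus at least five is a counterexample. For stable minimal surfaces, we find an obstruction on a compact surface with boundary. If $X$ is a closed Riemann surface without automorphisms and $D$ is a small disk, then $X\setminus D$ is not conformal to any embedded stable minimal surface, whatever its boundary curve.
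\end{abstract}

\maketitle

\section{Introduction}

A \emph{conformal minimal immersion} of a Riemann surface $M$ is a conformal immersion $x:M\to\R^n$ with harmonic coordinates. As in \cite{AFL}, it is an \emph{embedding} if it is a homeomorphism onto its image. For an open Riemann surface $M$, consider the following conditions:

\begin{enumerate}[(a)]
\item $M$ has a proper conformal minimal embedding in $\R^3$;
\item $M$ has a complete conformal minimal embedding in $\R^3$;
\item $M$ has a conformal minimal embedding in $\R^3$;
\item $M$ has a conformal minimal immersion in $\R^3$.
\end{enumerate}

Each condition implies the next. Condition (d) always holds, and Alarc\'on and L\'opez showed that the immersion can be made proper \cite{AL}. Condition (c) always holds if the word ``minimal'' is deleted, by a theorem of R\"uedy \cite{Ruedy}. It also holds with two more dimensions \cite[Theorem 1.2]{AFL}.

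\begin{thm}[Alarc\'on--Forstneri\v c--L\'opez]
Every open Riemann surface has a proper conformal minimal embedding in $\R^5$.
\end{thm}

Conditions (a) and (b), on the other hand, are very restrictive. They are equivalent for surfaces of finite topology \cite{CM}, and the case of one end is described by the following result \cite[Theorem 1.1]{BB}.

\begin{thm}[Bernstein--Breiner]\label{thm:BB}
A complete, embedded, non-flat minimal surface in $\R^3$ with finite topology and one end is conformal to a once-punctured closed surface. After a rotation, the height differential $\omega=2\partial x_3$ and the logarithmic differential $dG/G$ of the stereographic Gauss map extend meromorphically, with double poles at the puncture.
\end{thm}

These results do not decide whether every open Riemann surface satisfies (c). For instance, the disk satisfies (c) but not (b). There is no topological obstruction either, since one may take subdomains of a triply periodic minimal surface. As far as we know, all the conformal obstructions in the literature assume completeness, properness, or some condition on the boundary. We give two that assume none of these.

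The first concerns compact surfaces with boundary. Recall that a minimal surface with second fundamental form $A$ is \emph{stable} if $\int|A|^2\eta^2\leq\int|\nabla\eta|^2$ for every Lipschitz function $\eta$ vanishing on its boundary. Every compact bordered Riemann surface has a stable conformal minimal immersion, because it immerses holomorphically in the plane \cite{GN}. Every topological type is also realized by a stable embedding, because thin neighborhoods of graphs in a minimal surface are stable.

\begin{thm}\label{thm:bordered}
Let $X$ be a closed Riemann surface with no non-trivial conformal automorphism, and let $p\in X$. If $D$ is a sufficiently small open disk around $p$, then $X\setminus D$ has no stable conformal minimal embedding in $\R^3$.
\end{thm}

\begin{remark}
The hypothesis holds for a generic surface of any genus $g\geq3$. If a bordered surface contains $k$ disjoint copies of $X\setminus D$, then each of its conformal minimal embeddings has Morse index at least $k$.
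\end{remark}

The second theorem does not assume stability. It shows that condition (c) can fail, so that the theorem of Alarc\'on, Forstneri\v c and L\'opez is false in $\R^3$ even for non-proper embeddings.

\begin{thm}\label{thm:punctured}
Let $g\geq5$. For almost every point $(X,p)$ of the Teichm\"uller space $\mathcal T_{g,1}$, the surface $X\setminus\{p\}$ has no conformal minimal embedding in $\R^3$.
\end{thm}

We have not been able to remove the stability hypothesis from Theorem \ref{thm:bordered}. The analogue of (c) for compact bordered surfaces therefore remains open.

\section{The square root of the distance}

Let $x:M\to\R^3$ be a conformal minimal immersion with unit normal $\nu$, and write $E(z,w)=|x(z)-x(w)|$. A \emph{test disk} at $(z,w)\in M\times M$ is a germ $s\mapsto(z(s),w(s))$ at $0\in\C$, passing through $(z,w)$ with non-zero differential, such that $z(s)$ is holomorphic and $w(s)$ is holomorphic or antiholomorphic.

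Neel coupled Brownian motions on two minimal surfaces so that their distance is dominated, after a time change, by a two-dimensional Bessel process \cite{Neel}. That is a statement about $\log E$. Letting the two points move at different speeds gives the following statement about $\sqrt E$.

\begin{lem}\label{lem:twopoint}
Suppose that $E(z,w)>0$, and let $e$ be the unit vector in the direction of $x(z)-x(w)$. There is a test disk at $(z,w)$ along which $\Delta\sqrt E\leq0$ at $s=0$. If $\langle\nu(z),e\rangle\langle\nu(w),e\rangle\geq1/3$, then it can be chosen holomorphic.
\end{lem}

\begin{proof}
The two tangent planes have oriented orthonormal bases $(a_j,b_j)$, $j=1,2$, where $a_j=c_ju_j+s_je$, $s_j\geq 0$, and $(u_j,b_j,e)$ is a positive orthonormal frame. Here $c_1=\langle\nu(z),e\rangle$ and $c_2=\langle\nu(w),e\rangle$. Put $n_j=a_j-ib_j$.

Along a test disk, $x(z(s))-x(w(s))$ is harmonic. Its differential at $0$ is $\re(v\,ds)$, where $v=\alpha n_1+\beta n_2$ in the holomorphic case and $v=\alpha n_1+\beta\bar n_2$ otherwise. Every $(\alpha,\beta)\neq(0,0)$ occurs. We have
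\[
\Delta\sqrt E=\tfrac12E^{-3/2}Q(v,v),\qquad Q(v,v)=|v|^2-\tfrac32|\langle v,e\rangle|^2 .
\]
It suffices to show that the Hermitian form $Q$ has non-positive Gram determinant on $(n_1,n_2)$ or on $(n_1,\bar n_2)$.

Let $\phi$ be the angle from $u_1$ to $u_2$, and set $k=c_1c_2$, $m=s_1s_2$ and $y=m\cos\phi$. Then $Q(n_j,n_j)=(1+3c_j^2)/2$ and
\begin{align*}
|Q(n_1,n_2)|^2&=\big((1+k)\cos\phi-m/2\big)^2+(c_1+c_2)^2\sin^2\phi,\\
|Q(n_1,\bar n_2)|^2&=\big((1-k)\cos\phi+m/2\big)^2+(c_1-c_2)^2\sin^2\phi.
\end{align*}
Using $(1\pm k)^2-(c_1\pm c_2)^2=m^2$, we get
\begin{align*}
|Q(n_1,n_2)|^2-Q(n_1,n_1)Q(n_2,n_2)&=(2k-y)(1-k-y),\\
|Q(n_1,\bar n_2)|^2-Q(n_1,n_1)Q(n_2,n_2)&=(y-2k)(1+k+y).
\end{align*}
Since $|y|+|k|\leq1$, the first expression is non-negative if $y\leq2k$, and the second is non-negative if $y\geq2k$. If $k\geq1/3$, then $y\leq1-k\leq2k$.
\end{proof}

We also need a version for closed sets. Call a closed set $Z\subset\R^3$ \emph{minimal} if, whenever $F$ is a $C^2$ function such that $F|_Z$ has a local maximum at $q$ and $\nabla F(q)\neq0$, the trace of $\Hess F(q)$ on $\nabla F(q)^\perp$ is non-positive. This is a form of White's barrier condition \cite{White}. When $Z$ is a properly immersed minimal surface, the next lemma is due to Colding and Minicozzi \cite{CM2}.

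\begin{lem}\label{lem:sqrt}
Let $\varrho$ be the distance to a non-empty minimal set $Z$ disjoint from $x(M)$. Then $\sqrt\varrho\circ x$ is superharmonic on $M$.
\end{lem}

\begin{proof}
Suppose that a $C^2$ function $\psi$ touches $\varrho$ from below at a point $a$ with $r=\varrho(a)>0$. We claim that $\Hess\sqrt\psi(a)$ has non-positive trace on every plane $T$.

Let $q\in Z$ be nearest to $a$, and put $e=(a-q)/r$. Then $\nabla\psi(a)=e$. Choose an orthonormal basis $e_1,e_2$ of $e^\perp$ such that $T$ is spanned by $e_1$ and $e_2'=\cos\theta\,e_2+\sin\theta\,e$, with $\cos\theta\geq0$. Let $\sigma=(1+\cos\theta)/2$, and let $L$ be a linear map with $Le_1=e_1/\sigma$ and $Le_2=e_2'/\sigma$. The function
\[
F(y)=\psi\big(a+L(y-q)\big)-|a+L(y-q)-y|
\]
is non-positive on $Z$ near $q$. At $q$ it vanishes and has gradient $e$. The minimality of $Z$ gives
\[
\tr_T\Hess\psi(a)\leq\frac{(1-\sigma)^2+(\cos\theta-\sigma)^2}{r}=\frac{(1-\cos\theta)^2}{2r}\leq\frac{\sin^2\theta}{2r},
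\]
which is the claim.

If $\sqrt\varrho\circ x$ is not superharmonic, then there are a small closed disk $U\subset M$ and a smooth function $u$ with $\Delta u>0$ on $U$ such that $\sqrt\varrho\circ x-u$ attains its minimum over $U$ only at interior points. Use normal coordinates $(z,t)$ on a tube around $x(U)$. For large $C$, the function $\sqrt\varrho-u(z)+Ct^2$ has an interior minimum in the tube, and $Ct^2\to0$ at this minimum as $C\to\infty$. Up to an additive constant, $u-Ct^2$ touches $\sqrt\varrho$ from below there. The trace of its Hessian on the tangent plane to the level set of $t$ is $\Delta u+O(t)+O(Ct^2)$, because that level set has mean curvature $O(t)$. This is positive for large $C$, contradicting the claim.
\end{proof}

We fix some notation for the rest of the paper. Let $X$ be a closed surface of genus $g\geq3$, with its hyperbolic metric and distance $d$, and let $Y=X\setminus\{p\}$. Let $\ell:Y\to[0,\infty)$ be a Green's function, so that $\ell+\log|t|$ is smooth in a coordinate $t$ centered at $p$, and
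\[
\Delta\ell=\frac{2\pi}{\Area(X)}\leq\frac14 .
\]
For large $L$, the set $K_L=\{\ell\leq L\}$ is the complement of a disk around $p$. For $a<b$, let $\eta_{a,b}$ be the function equal to $1$ on $K_a$, equal to $0$ outside $K_b$, and affine in $\ell$ in between. Then
\begin{equation}\label{eq:cutoff}
\int|\nabla\eta_{a,b}|^2\leq\frac{2\pi}{b-a}.
\end{equation}

\section{The next sheet up}

Let $X$ be as in Theorem \ref{thm:bordered}; its genus is necessarily at least $3$. Throughout this section and the next, we suppose that the theorem is false. Then for all large $n$ there is a stable conformal minimal embedding
\[
x_n=(f_n,h_n):K_n\to\C\times\R .
\]
By stability and \eqref{eq:cutoff}, the spherical area of the Gauss map of $x_n$ tends to $0$ on every compact subset of $Y$. The Gauss maps therefore form a normal family whose limits are constant. After rotating, restricting and renumbering, we may assume that the normals tend to $(0,0,1)$ uniformly on $K_n$. Then $f_n$ is an orientation-preserving local diffeomorphism whose maximal dilatation tends to $1$.

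Write $z\prec w$ if $f_n(z)=f_n(w)$ and $h_n(z)<h_n(w)$. Since $x_n$ is injective, this is a total order on each of the finite fibers of $f_n$, and the order is preserved along local sheets. The goal of this section is to show that the sheet directly above a point $z$ is always found very close to $z$ in $X$.

\begin{prop}\label{prop:next}
After passing to a subsequence, there are numbers $L_n\to\infty$ and maps $\tau_n:K_{L_n}\to K_n$ such that $z\prec\tau_n(z)$, no point $u\in K_{L_n}$ satisfies $z\prec u\prec\tau_n(z)$, and $\tau_n$ tends to the identity locally uniformly on $Y$.
\end{prop}

We first construct $\tau_n$ on a graph. Fix a large $L$, and put $K=K_{L+1}$. Take a smooth triangulation of $K_{L+1/2}$ by triangles of diameter less than $1/L$. Together with the disk $\Delta_0$ around $p$, the triangles form the faces of a cell decomposition of $X$. Let $\Gamma$ be its $1$-skeleton. The following argument is a weighted version of the Euler characteristic count in Ahlfors's theory of covering surfaces \cite{Ahlfors}.

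\begin{lem}\label{lem:graph}
For large $n$, after moving the cell decomposition by a small isotopy, there is an embedding $\tau:\Gamma\to K_n$ such that $z\prec\tau(z)$ and no point of $K$ lies strictly between $z$ and $\tau(z)$. The map $\tau$ extends to a homeomorphism of $X$ which satisfies $f_n\circ\tau=f_n$ near $\Gamma$.
\end{lem}

\begin{proof}
Let $\eta=\eta_{L+1,n-1}$. Let $P$ be the set of pairs $z\prec w$ with $z$ interior to $K$ and $w$ interior to $K_n$. This is a surface on which both $z$ and $w$ are local coordinates, and the transition between them is $2$-quasiconformal. We give $P$ the metric pulled back by $z$. Define locally Lipschitz functions on $P$ by
\[
r(z,w)=\sum_{z\prec u\prec w}\eta(u)^2,\qquad
\Phi=\min\{r+\eta(w)^2,1\}-\min\{r,1\}.
\]
The function $\Phi$ vanishes outside the open set $P_0=\{r<1\}$. If $(z,w)\in P_0$, then $z$ is the highest point of $K$ below $w$. Hence the projection $w:P_0\to X$ is injective, and
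\[
\int_{P_0}|\nabla(\eta\circ w)|^2\leq2\int|\nabla\eta|^2=o(1).
\]
Over a given $z$, the sum of $\eta(w)^2$ over the points of $P_0$ is less than $2$. At all these points but the highest we have $\Phi=\eta(w)^2$, and at the highest we have $\Phi=\min\{\eta(w)^2,1-r\}$. Summing over them gives, almost everywhere,
\[
\sum|\nabla\Phi|\leq2\sum|\nabla(\eta\circ w)^2|\leq4\sqrt2\,\Big(\sum|\nabla(\eta\circ w)|^2\Big)^{1/2}.
\]
Thus $\int_P|\nabla\Phi|=o(1)$. Average over a fixed finite-dimensional family of diffeomorphisms near the identity whose evaluation at each point of $X$ is a submersion. By Fubini's theorem, we can move $\Gamma$ so that the total variation of $\Phi$ on the preimage of $\Gamma$ in $P$ is $o(1)$.

The map $f_n$ is not injective on $\Gamma$. Otherwise it would embed a neighborhood of $\Gamma$, which has positive genus, in the plane. Hence the function
\[
\sum_w\Phi(z,w)=\min\Big\{\sum_{w\succ z}\eta(w)^2,\,1\Big\}
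\]
takes the value $1$ somewhere on $\Gamma$, and so it is at least $1/2$ on all of $\Gamma$.

For almost every $t\in(0,1)$, the set $\Gamma_t=\{(z,w)\in P:z\in\Gamma,\ \Phi\geq t\}$ is a finite graph with no point of $\{\Phi=t\}$ over a vertex. Its projection to $\Gamma$ is a local homeomorphism away from $\{\Phi=t\}$. Let $b(t)$ be the number of its points with $\Phi=t$, and let $k(t)$ be the number of its points over a fixed vertex. Then
\[
\int_0^1b(t)\,dt=o(1),\qquad\int_0^1k(t)\,dt\geq\frac12 .
\]
Therefore some $\Gamma_t$ has a component $\Gamma'$ whose corresponding numbers satisfy $k\geq1$ and $b=o(1)k$.

Every point of $\Gamma$ has between $k-b$ and $k+b$ preimages in $\Gamma'$. It follows that $\chi(\Gamma')=k\chi(\Gamma)+O(b)$, where the constant depends only on the combinatorics of $\Gamma$. Let $N$ be a regular neighborhood of $\Gamma'$ in $P_0$. At most $b$ boundary circles of $N$ pass around a free end of $\Gamma'$. Each of the others covers the boundary of a face, and there are at most $k+b$ of them for each face. The closed surface $\widehat N$ obtained by capping off $N$ thus satisfies $\chi(\widehat N)\leq k\chi(X)+O(b)$. On the other hand, $w$ embeds $N$ in $X$, so
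\[
\chi(X)\leq\chi(\widehat N)\leq k\big(\chi(X)+o(1)\big).
\]
Since $\chi(X)<0$, this forces $k=1$, and then $b=0$.

Thus $\Gamma'$ is the graph of an embedding $\tau:\Gamma\to K_n$ with the required order properties. The subsurface $w(N)$ has the same genus as $X$ and has one boundary circle for each face. An Euler characteristic count shows that its complementary components are disks, so $\tau$ extends to a homeomorphism of $X$.
\end{proof}

The disk $X\setminus K_n$ is contained in $\tau(\Delta_1)$ for exactly one face $\Delta_1$, which may equal $\Delta_0$.

\begin{lem}\label{lem:fill}
Let $\Delta$ be a closed face other than $\Delta_0$ and $\Delta_1$. The extension of $\tau$ can be chosen so that, for every $z\in\Delta$, we have $z\prec\tau(z)$ and no point of $K$ lies strictly between $z$ and $\tau(z)$.
\end{lem}

\begin{proof}
Put $\Delta'=\tau(\Delta)$ and $f=f_n$. The disks $\Delta$ and $\Delta'$ are immersed by $f$ with the same boundary curve. For $u\in\partial\Delta$, the germs of $\Delta$ at $u$ and of $\Delta'$ at $\tau(u)$ have the same image. By the argument principle, the fibers of $f$ in $\Delta$ and in $\Delta'$ have the same cardinality off the boundary curve, and hence everywhere.

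If $u,z\in\partial\Delta$ and $u\prec z$, then $\tau(u)\preceq z\prec\tau(z)$, because $z\in K$. So $\tau$ preserves the order on $\partial\Delta$. For $z\in\partial\Delta$, let
\[
I(z)=\#\{u\in\Delta:u\prec z\}-\#\{u\in\Delta':u\prec\tau(z)\}.
\]
As $z$ moves, a sheet below $z$ enters or leaves $\Delta$ at a point $u$ exactly when a sheet below $\tau(z)$ enters or leaves $\Delta'$ at $\tau(u)$. Thus $I$ is constant. At a point of $\partial\Delta$ where $\re f$ is maximal, both fibers consist of boundary points only. Hence $I=0$.

Now define $\tau:\Delta\to\Delta'$ to be the order-preserving bijection on each fiber. Since $I=0$, this agrees with the given map on $\partial\Delta$. It therefore matches boundary sheets with boundary sheets having the same local image, and interior sheets with interior sheets. So it is a homeomorphism. The conditions $z\prec\tau(z)$, $z=\tau(z)$ and $z\succ\tau(z)$ are all open, so the first holds throughout $\Delta$.

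Finally, let $W$ be the set of $u\in K$ such that $z\prec u\prec\tau(z)$ for some $z\in\Delta$. Such a $z$ cannot lie on $\partial\Delta$, so $W$ is open in $K$. It is closed because $\Delta$ is compact and $f$ is locally injective. It does not contain the lowest point of a fiber of $f|_K$. As $K$ is connected, $W$ is empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:next}]
Apply the two lemmas with $L$ tending slowly to infinity with $n$. We obtain homeomorphisms $\tau_n$ of $X$ which, outside two faces, satisfy $f_n\circ\tau_n=f_n$ and hence have dilatation tending to $1$. The face $\Delta_0$ shrinks to $p$, and we may assume that $\Delta_1$ shrinks to a point $p'$.

Since $X$ is closed and hyperbolic, a subsequence converges locally uniformly on $X\setminus\{p,p'\}$ to a map which is either constant or a conformal embedding. The limit is not constant, because $\tau_n$ sends essential loops to essential loops. It thus extends to an automorphism of $X$, which must be the identity.

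A small circle around $p'$ is then mapped close to itself, so $\tau_n(\Delta_1)$ also shrinks to $p'$. As this disk contains $p$, we have $p'=p$. The proposition follows if $L_n$ tends to infinity slowly enough.
\end{proof}

The same argument applies with the order reversed. We pass to a subsequence for which both versions of the proposition hold.

\section{Bordered surfaces with no stable embedding}

We compare $E_n(z,w)=|x_n(z)-x_n(w)|$ with two functions of the hyperbolic distance. The first comparison fixes the scale of $x_n$. The second uses the negative curvature of $X$, as in Ahlfors's version of the Schwarz Lemma \cite{Ahlfors2}.

Fix $\delta\in(0,1)$ smaller than the injectivity radius of $X$, and put $d_\delta=\min\{d,\delta\}$. For $\eps,T>0$, define functions on $Y\times Y$ by
\begin{align*}
\Theta_1(z,w)&=d_\delta(z,w)-\eps\big(2+\ell(z)+\ell(w)\big),\\
\Theta_2(z,w)&=T+\log\frac{\sinh(d_\delta(z,w)/2)}{\sinh(\delta/2)}-\ell(z)-\ell(w).
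\end{align*}
The sets $\{\Theta_j\geq0\}$ are compact and disjoint from the diagonal. Also, $\Theta_1\leq\delta$ and $\Theta_2\leq T$.

\begin{lem}\label{lem:convex}
Suppose that $0<d(z,w)<\delta$. If $\Theta_1(z,w)>0$, then $\Delta\Theta_1>0$ along every test disk at $(z,w)$. Along every holomorphic test disk, $\Delta\Theta_2>0$.
\end{lem}

\begin{proof}
Let $S>0$ be the sum of the squared hyperbolic speeds of $z(s)$ and $w(s)$. Consider a tangent vector to $X\times X$ whose components normal to the geodesic from $z$ to $w$ are $a$ and $b$. The Hessian of $d$ on this vector is
\[
\frac{(a^2+b^2)\cosh d-2ab}{\sinh d}\geq(a^2+b^2)\tanh(d/2).
\]
The maps $z(s)$ and $w(s)$ are harmonic and weakly conformal, so $\Delta d\geq S\tanh(d/2)$. If $\Theta_1>0$, then $d>2\eps$, and $\Delta\Theta_1\geq S(\tanh(d/2)-\eps/4)>0$.

In the disk model, $\sinh^2(d/2)=|z-w|^2/\big((1-|z|^2)(1-|w|^2)\big)$. Along a holomorphic test disk we therefore have $\Delta\log\sinh(d/2)=S/2$, and $\Delta\Theta_2\geq S/4$.
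\end{proof}

Call a pair $(z,w)$ \emph{separated} if $d(z,w)\geq\delta/20$ and both points are at distance at least $\delta/4$ from $p$. We choose the constants in the following order:

\begin{enumerate}[(i)]
\item $T$ is so large that $\Theta_2\geq\frac{\sqrt3}2T$ on all separated pairs;
\item $K^*\subset Y$ is a compact set whose interior contains both projections of $\{\Theta_2\geq0\}$, and $\rho>0$ is smaller than both $\delta$ and $d(K^*,p)$;
\item $\eps$ is so small that $\Theta_1>0$ on the compact set
\[
\mathcal K=\{\Theta_2\geq0\}\cup\{(z,w):z\in K^*,\ d(z,w)=\rho\}.
\]
\end{enumerate}

Rescale $x_n$ so that the minimum of $\sqrt{E_n}/\Theta_1$ on $\{\Theta_1>0\}$ is $1$. There is then a constant $c>0$, independent of $n$, such that
\begin{equation}\label{eq:lower}
E_n\geq c\quad\text{on }\mathcal K .
\end{equation}
At a minimizing pair, $\sqrt{E_n}-\Theta_1$ has a local minimum. By Lemmas \ref{lem:twopoint} and \ref{lem:convex}, this cannot happen where $d<\delta$. So for each large $n$ there is a pair satisfying
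\begin{equation}\label{eq:far}
\Theta_1>0,\qquad d\geq\delta,\qquad E_n\leq\delta^2 .
\end{equation}

\begin{lem}\label{lem:slide}
Suppose that $z_n$ tends to an interior point $z$ of $K^*$, and that $y_n\in\C$ stays a bounded distance from $f_n(z_n)$. Then there are points $z_n'\to z$ with $f_n(z_n')=y_n$ and $h_n(z_n')-h_n(z_n)\to0$.
\end{lem}

\begin{proof}
Starting at $z_n$, lift a straight segment of length at most $c/2$ through $f_n$. The image of the lift under $x_n$ has slope $o(1)$, and hence length less than $c$. By \eqref{eq:lower}, the lift never reaches distance $\rho$ from $z_n$. Thus $f_n$ has an inverse branch on the disk of radius $c/2$ around $f_n(z_n)$, with values in the ball of radius $\rho$ around $z_n$.

After translating their domains, these branches form a normal family whose limits are constants or conformal embeddings. A non-constant limit would give a fixed disk in $Y$ on which infinitely many $f_n$ are injective. This is impossible, since $f_n\circ\tau_n=f_n$, the maps $\tau_n$ have no fixed point, and they tend to the identity. So the branches converge to the constant $z$.

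Apply this a bounded number of times, with steps of length at most $c/4$, to lift the segment from $f_n(z_n)$ to $y_n$. Let $z_n'$ be the endpoint of the lift.
\end{proof}

Let $m_n$ be the minimum of $E_n$ over all separated pairs. By \eqref{eq:lower}, $m_n\geq c$.

\begin{lem}\label{lem:half}
Suppose that $(z_n,w_n)$ stays in a compact subset of $Y\times Y$, that $d(z_n,w_n)\geq\delta$, and that $E_n(z_n,w_n)$ is bounded. Then
\[
2m_n\leq E_n(z_n,w_n)+o(1).
\]
\end{lem}

\begin{proof}
It is enough to argue along subsequences. Exchanging the two points if necessary, we may assume that $z_n\to z$ with $d(z,p)\geq\delta/2$. By Lemma \ref{lem:slide}, we may also assume that $f_n(z_n)=f_n(w_n)$. This increases $E_n(z_n,w_n)$ by at most $o(1)$ and keeps $d(z_n,w_n)\geq\delta-o(1)$. Suppose that $z_n\prec w_n$, the other case being symmetric.

Let $B$ be the ball of radius $\delta/5$ around $z$. Set $u_0=z_n$, and define $u_{j+1}=\tau_n(u_j)$ for as long as $u_j\in B$. The steps have length $o(1)$, so $u_{j+1}\neq w_n$. By Proposition \ref{prop:next}, $w_n$ does not lie between $u_j$ and $u_{j+1}$. By induction,
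\[
u_0\prec u_1\prec u_2\prec\dots\prec w_n .
\]
Since fibers are finite, the sequence must leave $B$. Let $i$ be the first index with $d(u_0,u_i)\geq\delta/20$, and let $j>i$ be the first with $d(u_i,u_j)\geq\delta/20$. Both points lie in $B$, so the pairs $(u_0,u_i)$ and $(u_i,u_j)$ are separated. Therefore
\[
2m_n\leq h_n(u_j)-h_n(u_0)\leq E_n(z_n,w_n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bordered}]
By \eqref{eq:far} and Lemma \ref{lem:half}, the sequence $m_n$ is bounded. Let $\mu_n$ be the minimum of $\sqrt{E_n}/\Theta_2$ on $\{\Theta_2>0\}$, attained at $(z_n,w_n)$. Our choice of $T$ gives $\mu_n^2\leq4m_n/(3T^2)$. Hence
\[
c\leq E_n(z_n,w_n)=\mu_n^2\,\Theta_2(z_n,w_n)^2\leq\tfrac43m_n .
\]
In particular, $\Theta_2(z_n,w_n)$ is bounded away from $0$.

If $d(z_n,w_n)\geq\delta$ for infinitely many $n$, then Lemma \ref{lem:half} gives $2m_n\leq\frac43m_n+o(1)$ for those $n$. This contradicts $m_n\geq c$. So $d(z_n,w_n)<\delta$ for large $n$.

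Pass to a subsequence along which $z_n$ converges, and let $z_n'$ be given by Lemma \ref{lem:slide} with $y_n=f_n(w_n)$. Replacing $z_n$ by $z_n'$ changes $\Theta_2$ by $o(1)$. The minimality of $\mu_n$ therefore implies
\[
|h_n(z_n)-h_n(w_n)|+o(1)=E_n(z_n',w_n)\geq(1-o(1))\,E_n(z_n,w_n).
\]
Thus the chord from $x_n(z_n)$ to $x_n(w_n)$ becomes vertical. Both normals tend to $(0,0,1)$, so Lemma \ref{lem:twopoint} provides a holomorphic test disk along which $\Delta\sqrt{E_n}\leq0$. By Lemma \ref{lem:convex}, the function $\sqrt{E_n}-\mu_n\Theta_2$ has negative Laplacian along this disk. But it has a local minimum at $(z_n,w_n)$, a contradiction.
\end{proof}

\section{Punctured surfaces with no embedding}

We now drop the assumptions of the last two sections. The first step is to show that a puncture forces properness. We use the set where the area blows up, following White \cite{White}.

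\begin{lem}\label{lem:proper}
Every conformal minimal embedding $x:Y\to\R^3$ is proper.
\end{lem}

\begin{proof}
Give $Y$ the induced metric. Let $Z$ be the closed set of points in $\R^3$ all of whose neighborhoods have preimages of infinite area. It lies in the closure of $x(Y)$. It is disjoint from $x(Y)$, because $x$ is a homeomorphism onto its image.

We claim that $Z$ is minimal. Suppose that $F$ violates the definition at $q$, with $F(q)=0$. Replace $F(y)$ by $F(y)+CF(y)^2-|y-q|^4$, with $C$ large. On a small closed ball $B$ around $q$, the trace of $\Hess F$ on every plane is then at least some $\gamma>0$, and $F<0$ on $(Z\cap B)\setminus\{q\}$.

Let $\chi$ be a smooth cutoff supported in $B$ and equal to $1$ near $q$. Choose $a>0$ such that the compact set $\supp\nabla\chi\cap\{F\geq-a\}$ misses $Z$. Its preimage has finite area. On $Y$, put $v=\max\{F\circ x+a,0\}$ and $\psi=(\chi\circ x)\,\eta_{j,2j}$. Integrating by parts,
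\[
\gamma\int\psi^2v\leq\int\psi^2v\,\Delta(F\circ x)=-\int\psi^2|\nabla v|^2-2\int\psi v\langle\nabla\psi,\nabla v\rangle\leq\int v^2|\nabla\psi|^2 .
\]
The right side is bounded as $j\to\infty$, by \eqref{eq:cutoff} and the choice of $a$. So the area is finite near $q$. This contradiction proves the claim.

If $Z$ were non-empty, Lemma \ref{lem:sqrt} would give a positive superharmonic function on $Y$ with infimum $0$. But positive superharmonic functions on $Y$ are constant. Hence the preimage of every ball has finite area.

Let $t$ be a coordinate centered at $p$. The map $x$ is unbounded, since otherwise it would extend harmonically to $X$. By the maximum principle, the maximum of $|x|$ on $\{|t|=r\}$ tends to infinity as $r\to0$. For any $R>0$, the function $\min\{|x|,4R\}$ has finite Dirichlet integral. Its oscillation is therefore less than $R$ on a sequence of circles $\{|t|=r_j\}$ with $r_j\to0$, and so $|x|>3R$ on these circles for large $j$.

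By the monotonicity formula, each annulus between two consecutive circles that meets $\{|x|\leq R\}$ contributes area at least $\pi R^2$ to $\{|x|\leq2R\}$. Only finitely many annuli can do so. Thus $\{|x|\leq R\}$ is compact.
\end{proof}

It remains to count the parameters in Theorem \ref{thm:BB}. We use the foliation of the space of differentials with imaginary periods by the level sets of these periods, as in \cite{GK}.

\begin{proof}[Proof of Theorem \ref{thm:punctured}]
For $g\geq5$, the surfaces carrying a meromorphic function of degree $2$ or $3$ form a proper analytic subset of $\mathcal T_{g,1}$. We discard this subset.

Let $\mathcal H$ be the space of triples $(X,p,\omega)$, where $\omega$ is a meromorphic $1$-form whose only pole is a double pole at $p$. It is stratified by the multiplicities of the $2g$ zeros of $\omega$. On a stratum with $k$ distinct zeros, the $2g$ absolute periods and the $k-1$ relative periods between the zeros are local holomorphic coordinates \cite{BCGGM}. Let $\mathcal R\subset\mathcal H$ be the set where the absolute periods are imaginary. Its intersection with such a stratum has real dimension $2g+2(k-1)$. This is at most $6g-4$ unless all the zeros are simple.

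Let $\mathcal B\subset\mathcal R$ be the set of triples arising from Theorem \ref{thm:BB}. By Lemma \ref{lem:proper}, we must show that its projection $\mathcal E$ to $\mathcal T_{g,1}$ has measure zero.

Consider a triple in $\mathcal B$ with simple zeros, and let $\Omega=dG/G$. The Gauss map has a simple zero or pole at each zero of $\omega$, and nowhere else in $Y$. Therefore:

\begin{itemize}
\item[$(*)$] $\Omega$ has simple poles of residue $\pm1$ at the zeros of $\omega$, at most a double pole at $p$, and no other pole, and all its periods lie in $2\pi i\mathbb Z$.
\end{itemize}

Work in a small coordinate ball of the stratum of simple zeros, with a continuously varying symplectic basis of cycles avoiding $p$ and the zeros. Fix the residues and periods of $\Omega$; there are countably many choices. The forms with the given poles, residues and $a$-periods can be written $\Omega_0+\kappa\beta$ with $\kappa\in\C$. Here $\Omega_0$ and $\beta$ vary holomorphically, and $\beta$ has a double pole at $p$, no other pole, and zero $a$-periods. Some $b$-period of $\beta$ is non-zero, since $X$ is not a sphere. Hence the triples for which the $b$-periods can also be matched form a complex analytic set $\mathcal V$, on which $\kappa$ is holomorphic.

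We claim that $\mathcal V$ has empty interior in each level set of the absolute periods. Suppose that $(X,p,\omega)$ is an interior point. Let $q$ be a zero of $\omega$, and choose a coordinate $\zeta$ at $q$ with $\omega=d(\zeta^2)$. Cut out a small disk around $q$, and glue in a disk with coordinate $\zeta_s=\sqrt{\zeta^2-s}$. The form $\omega$ extends over the new disk as $d(\zeta_s^2)$, and its absolute periods do not change. For small $s$ the new triple thus lies in $\mathcal V$, and we get a holomorphic family of forms $\Omega_s$ satisfying $(*)$.

On the part of the surface that is unchanged, the derivative of $\Omega_s$ at $s=0$ has no periods or residues. It equals $d\psi$ for a meromorphic function $\psi$ whose only possible pole is a simple pole at $p$. On the new disk we have $\Omega_s=d\big(\pm\log\zeta_s+k_s(\zeta_s)\big)$, with $k_s$ holomorphic. Differentiating on the gluing annulus gives
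\[
\psi=\mp\frac1{2\zeta^2}-\frac{k_0'(\zeta)}{2\zeta}+\frac{\partial k_s}{\partial s}\Big|_{s=0}(\zeta)+\text{constant}.
\]
So $\psi$ extends to a meromorphic function of degree $2$ or $3$ on $X$. We have excluded such surfaces, which proves the claim.

The level sets have complex dimension $2g-1$, so $\mathcal V$ meets each of them in a set of real dimension at most $4g-4$. The real analytic set $\mathcal V\cap\mathcal R$ therefore has dimension at most $2g+(4g-4)=6g-4$. It follows that $\mathcal B$ has Hausdorff dimension at most $6g-4$.

Finally, $\mathcal B$ is invariant under multiplying $\omega$ by positive numbers, which rescales the minimal surface. Let $\|\omega\|$ be the norm of the leading coefficient of $\omega$ at $p$ in the hyperbolic metric of $X$. The smooth map $(X,p,\omega)\mapsto(X,p,\|\omega\|)$ sends $\mathcal B$ onto $\mathcal E\times(0,\infty)$, inside a manifold of dimension $6g-3$. This product has measure zero, and hence so does $\mathcal E$.
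\end{proof}

\bibliographystyle{amsalpha}

\begin{thebibliography}{BCG{$^{+}$}19}

\bibitem[AFL16]{AFL}
A.~Alarc\'on, F.~Forstneri\v c, and F.J. L\'opez, \emph{Embedded minimal surfaces in $\R^n$}, Math. Z. \textbf{283} (2016), 1--24.

\bibitem[Ahl35]{Ahlfors}
L.V. Ahlfors, \emph{Zur Theorie der \"Uberlagerungsfl\"achen}, Acta Math. \textbf{65} (1935), 157--194.

\bibitem[Ahl38]{Ahlfors2}
\bysame, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem[AL12]{AL}
A.~Alarc\'on and F.J. L\'opez, \emph{Minimal surfaces in $\R^3$ properly projecting into $\R^2$}, J. Differential Geom. \textbf{90} (2012), 351--381.

\bibitem[BB11]{BB}
J.~Bernstein and C.~Breiner, \emph{Conformal structure of minimal surfaces with finite topology}, Comment. Math. Helv. \textbf{86} (2011), 353--381.

\bibitem[BCG{$^{+}$}19]{BCGGM}
M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, and M.~M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. \textbf{6} (2019), 196--233.

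\bibitem[CM08]{CM}
T.H. Colding and W.P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. (2) \textbf{167} (2008), 211--243.

\bibitem[CM26]{CM2}
\bysame, \emph{Distance between minimal surfaces and flows}, preprint, \href{https://arxiv.org/abs/2605.10589}{\tt arXiv:2605.10589}, 2026.

\bibitem[GK09]{GK}
S.~Grushevsky and I.~Krichever, \emph{The universal Whitham hierarchy and the geometry of the moduli space of pointed Riemann surfaces}, Surv. Differ. Geom., vol.~14, Int. Press, 2009, pp.~111--129.

\bibitem[GN67]{GN}
R.C. Gunning and R.~Narasimhan, \emph{Immersion of open Riemann surfaces}, Math. Ann. \textbf{174} (1967), 103--108.

\bibitem[Nee09]{Neel}
R.W. Neel, \emph{A martingale approach to minimal surfaces}, J. Funct. Anal. \textbf{256} (2009), 2440--2472.

\bibitem[R{\"u}e71]{Ruedy}
R.A. R\"uedy, \emph{Embeddings of open Riemann surfaces}, Comment. Math. Helv. \textbf{46} (1971), 214--225.

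\bibitem[Whi16]{White}
B.~White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. \textbf{102} (2016), 501--535.

\end{thebibliography}

\end{document}
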